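# The front and the genealogy of a spatial population under selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a population living on a $d$-dimensional discrete torus. Children inherit the fitness of their parent up to a random mutation and may migrate to a neighboring point, and each point keeps its $N$ fittest newborns. We identify the limit of this system, in every dimension, on distances of order $(\log N)^{3/2}$ and times of order $(\log N)^3$. The exponential of the fitness profile converges to the solution of the stochastic heat equation with multiplicative $1$-stable Lévy noise. The ancestral lines of a sample converge to continuum directed polymers in that noise, which merge when they pass through a common atom. This establishes, for large local populations, the link between selection in space and directed polymers proposed by Brunet, Derrida and Simon. The Bolthausen–Sznitman coalescent is the zero-dimensional case.

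## 1. Introduction

A branching random walk with selection describes $N$ individuals, each with a real-valued fitness. In every generation the individuals are replaced by their children, whose fitnesses are perturbed by mutations, and only the $N$ fittest children survive. Brunet, Derrida, Mueller and Munier [9, 10] predicted that such a population is driven by rare events, about one every $(\log N)^3$ generations, in which one family runs far ahead. Each event pushes the population forward and merges a positive fraction of its ancestral lines, so that the genealogy should be the Bolthausen–Sznitman coalescent [8]. Berestycki, Berestycki and Schweinsberg [2] proved this for branching Brownian motion with absorption.

In these models everyone competes with everyone else. When competition is local, a successful family has to spread through space, where it meets other successful families. Brunet, Derrida and Simon [11] argued that the ancestral lines should then behave like directed polymers in a random medium, the Bolthausen–Sznitman coalescent being only the mean-field case. Our purpose is to prove a statement of this kind.

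Fix integers $m\ge2$ and $d\ge0$, a number $\varrho\in(0,1)$ and a probability density $f$. The population lives on $(\mathbb Z/M\mathbb Z)^d$, whose points are called *demes*. A generation has two steps.

1. Each individual is replaced by $m$ children. Each child independently adds a mutation with density $f$ to the fitness of its parent. Independently of this, it moves with probability $\varrho$ to a uniformly chosen neighboring deme.
2. Each deme keeps its $N$ fittest newborns, or all of them if there are fewer than $N$.

When $d=0$ there is one deme and no migration, and this is model A of [10].

Let $\Lambda(u)=\log\big(m\int e^{ux}f(x)\,dx\big)$. We assume that there is $\theta>0$ such that $\Lambda$ is finite near $\theta$ and $\theta\Lambda'(\theta)=\Lambda(\theta)$. We also assume that $f(x)$ and $e^{\theta x}f(x)$ have bounded variation. Gaussian, uniform and exponential mutations all qualify. Fix $\kappa>0$ and put
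$$
\sigma^2=\theta^2\Lambda''(\theta),\qquad T_N=\frac{(\log N)^3}{\pi^2\sigma^2},\qquad M=\Big\lfloor\sqrt{\varrho T_N/(d\kappa)}\Big\rfloor, \tag{1}
$$
with $M=1$ if $d=0$.**Main result.** *Measure time in units of $T_N$ and space in units of $M$. As $N\to\infty$, the exponential of the recentered fitness profile converges to the solution of*
$$
\partial_tZ=\frac\kappa2\Delta Z+Z\,\dot{\mathcal L}, \tag{2}
$$
*where $\dot{\mathcal L}$ is space–time Lévy noise with jump measure $z^{-2}dz$. The ancestral lines of a sample converge to coalescing directed polymers in the environment $\dot{\mathcal L}$.*

The precise statements are Theorems 2 and 3.

### 1.1. Related models and conjectures

For a single deme, Bérard and Gouéré [1] proved the $(\log N)^{-2}$ correction to the speed. For branching Brownian motion with $N$ particles, Maillard [16] proved that the position of the front converges to a Lévy process on the time scale $(\log N)^3$, and Berestycki and Tough [3] identified the stationary profile. Schweinsberg [23] obtained the Bolthausen–Sznitman coalescent for a well-mixed model with beneficial mutations.

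For $d\ge1$ our population is a noisy front of Fisher–KPP type with $d$ transverse directions. Physicists have debated the fluctuations of such fronts and their relation to the KPZ equation [17, 25], and coupled fronts also arise in high-energy scattering [18]. We know of no earlier scaling limit for their transverse fluctuations or their genealogy.

The logarithm of the solution of (2) is a Lévy version of the Cole–Hopf solution of the KPZ equation, which Bertini and Giacomin [7] derived from an exclusion process. Equation (2) was studied by Saint Loubert Bié [22] and by Berger, Chong and Lacoin [4]. The associated polymer was constructed on $\mathbb R^d$ by Berger and Lacoin [6], who also obtained it from lattice polymers with heavy-tailed weights [5]. Our model has neither an environment nor heavy tails. Both are created by selection.

### 1.2. The stochastic heat equation with Lévy noise

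Let $\mathbb T=(\mathbb R/\mathbb Z)^d$, and let $P_t$ be the semigroup generated by $\frac\kappa2\Delta$, with kernel $p_t$. Consider a Poisson process of *atoms* $(s,y,z)\in(0,\infty)\times\mathbb T\times(0,\infty)$ with intensity $ds\,dy\,z^{-2}dz$. Fix a continuous function $Z^{\rm in}>0$ on $\mathbb T$.

For $0<\varepsilon<1$, keep only the atoms with $z>\varepsilon$. Let $Z^\varepsilon$ start from $Z^{\rm in}$, evolve by the semigroup $\varepsilon^tP_t$ between atoms, and receive at the atom $(s,y,z)$ a point mass $zZ^\varepsilon(s-,y)$ at $y$. Thus
$$
Z^\varepsilon(t,x)=\varepsilon^t\sum z_1\cdots z_j\;P_{s_1}Z^{\rm in}(y_1)\,p_{s_2-s_1}(y_2-y_1)\cdots p_{t-s_j}(x-y_j). \tag{3}
$$
The sum is over all chains of atoms with $s_1<\dots<s_j<t$, and the empty chain contributes $P_tZ^{\rm in}(x)$. The solution of (2) is, by definition, $Z=\lim_{\varepsilon\to0}Z^\varepsilon$.

### 1.3. Coalescing polymers

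Given the atoms, a *polymer* ending at $(t,x)$ is obtained as follows. Choose a chain with probability proportional to its term in (3). Choose a starting point with density proportional to $Z^{\rm in}(y)p_{s_1}(y_1-y)$, where $(s_1,y_1)=(t,x)$ for the empty chain. Join the successive points by Brownian bridges.

Take $n$ independent uniform points of $\mathbb T$ and conditionally independent polymers ending there at time $t$. Follow them backward in time, starting from the partition of $\{1,\dots,n\}$ into singletons. Each class follows the polymer of its least element, and classes merge when their polymers use the same atom. Let $\Pi^\varepsilon(s)$ be the partition after going back for a time $s$, and let $\xi^\varepsilon(s)\in\mathbb T^n$ be the locations of the $n$ lines.

**Proposition 1.** *Fix $t>0$. As $\varepsilon\to0$, $Z^\varepsilon(t,\cdot)$ converges in probability in $L^1(\mathbb T)$ to a limit $Z(t,\cdot)$, which is almost surely positive almost everywhere. The conditional finite-dimensional distributions of $(\Pi^\varepsilon,\xi^\varepsilon)$ given the atoms converge weakly, in probability, to those of a process $(\Pi(s),\xi(s))_{0\le s<t}$.*

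### 1.4. Main results

Initially, deme $y$ contains $\lfloor\sqrt N\rfloor$ individuals of fitness $\theta^{-1}\log Z^{\rm in}(y/M)$. Let $X_u$ denote the fitness of the individual $u$, and put
$$
W_j(y)=\sum e^{\theta X_u},
$$
where the sum is over the individuals of generation $j$ in deme $y$. The position of the front in that deme is measured by $\theta^{-1}\log W_j(y)$, as for the exponential model of [10].

**Theorem 2.** *There are deterministic numbers*
$$
v_N=\Lambda'(\theta)-\frac{\pi^2\sigma^2}{2\theta(\log N)^2}+O\Big(\frac{(\log\log N)^2}{(\log N)^3}\Big)
$$
*with the following property. Let*
$$
\mathcal Z_N(t,x)=\frac{\pi}{4\sqrt N}\,e^{-\theta v_Nj}\,W_j(\lfloor Mx\rfloor),\qquad j=\lceil tT_N\rceil.
$$
*Then the finite-dimensional distributions of the $L^1(\mathbb T)$-valued process $(\mathcal Z_N(t,\cdot),t>0)$ converge to those of $(Z(t,\cdot),t>0)$.*

Now fix $t>0$ and sample $n$ individuals uniformly from the whole of generation $\lceil tT_N\rceil$. Let $\Pi_N(s)$ be the partition that groups them according to their ancestors in generation $\lceil(t-s)T_N\rceil$. Let $\xi_N(s)\in\mathbb T^n$ list the demes of these ancestors, divided by $M$.

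**Theorem 3.** *The finite-dimensional distributions of $(\Pi_N(s),\xi_N(s))_{0\le s<t}$ converge to those of $(\Pi(s),\xi(s))_{0\le s<t}$. The convergence is joint with that of Theorem 2 at times in $(0,t]$.*

When $d=0$, each polymer uses an atom of size $z$ independently with probability $x=z/(1+z)$, and the image of $z^{-2}dz$ is $x^{-2}dx$. This is the Poisson construction of the Bolthausen–Sznitman coalescent [21], so we obtain the following special case.

**Corollary 4.** *If $d=0$, the limit of $\Pi_N$ is the Bolthausen–Sznitman coalescent.*

The conjecture of [11] also concerns fixed $N$ and $M\to\infty$, where KPZ exponents are expected. We prove nothing in that regime.

### 1.5. Overview of the proofs

Give each individual the weight $e^{\theta X}$. Almost all of the weight lies in a strip of width $\theta^{-1}\log N$, inside which it evolves deterministically (Sections 2 and 3). The two boundaries of the strip have different effects.

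At the right boundary, rare individuals found large families (Section 5). A family of mass $u$ appears at $y$ at rate $Z(y)\,dy\,u^{-2}du$. Acting alone, this would produce super-Brownian motion with Neveu's branching mechanism [14].

At the left boundary, a deme that is ahead has a higher threshold for survival. We show in Section 4 that this produces the drift $-Z(y)\log Z(y)$, shared proportionally among the families present. This drift moves the level at which jumps are compensated from $u=1$ to $u=Z(y)$. After the substitution $u=zZ(y)$, the rate of jumps no longer depends on $Z$, which explains why the limit is linear.

The drift has to be found with an error $o(1)$ in the position of the threshold. We do this with a weighted $L^1$ contraction, without any analysis of traveling waves. Section 6 compares the population with (2) by duality, and Section 7 treats the sample.

The strip, the sine weight and the separate treatment of individuals reaching the right boundary come from [2] and were developed in [16]. The contraction follows the principle of Crandall and Tartar [13] for monotone conservative maps. The use of an approximate dual goes back to Mytnik [19].

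### 1.6. Notational conventions

From now on we replace a fitness $X$ in generation $j$ by the *position* $\theta(X-\Lambda'(\theta)j)$. Then $\theta=1$, and $\hat f(x)=me^xf(x)$ is a centered probability density with variance $\sigma^2$ and exponential moments.

| Symbol | Value | Role |
|---|---|---|
| $L$ | $\log N$ | width of the strip |
| $\delta$ | $(\log L)^2$ | width of the boundary layers |
| $\ell$ | $\frac54\log L$ | a level that is rarely reached |
| $T$ | $\lceil L^2/\sigma^2\rceil$ | number of generations in a *block* |
| $\eta$ | $T/T_N=\pi^2/L+O(L^{-3})$ | rescaled duration of a block |
| $\lambda_j$ | $e^{-\pi^2\sigma^2j/2L^2}$, with $\lambda=\lambda_T$ | decay in the strip |
| $\gamma$ | $1/(20(d+1))$ | boxes have rescaled side about $L^{-\gamma}$ |

The constants $C,c>0$ may change from line to line. They may depend on the model, the time horizon, $n$ and the number of colors introduced below, but not on $N$, which is assumed large. A quantity is *negligible* if it is $O(e^{-c\delta})$. It remains so when multiplied by a power of $L$.

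## 2. Branching random walk in a strip

Let
$$
I=(-L,0),\qquad I^-=(-L+\delta,-\delta),\qquad I^+=(-L-\delta,\ell).
$$
The two components of $I^+\setminus I^-$ are the *left layer* and the *right layer*. Put
$$
h(x)=\frac4\pi\sin\Big(\frac{\pi|x|}L\Big)\mathbf 1_I(x),\qquad \mu(x)=\frac{\pi}{2L}\sin\Big(\frac{\pi|x|}L\Big)\mathbf 1_I(x).
$$
Then $\mu$ is a probability density and $\int h\mu=1$. Brownian motion will have variance $\sigma^2$ per unit time. Its kernel $q_j$, when killed outside $I$, satisfies $\mu q_j=\lambda_j\mu$. The sine expansion gives, in total variation,
$$
q_j(x,\cdot)=\lambda_jh(x)\mu+O(\lambda_j^4h(x)),\qquad j\ge T. \tag{4}
$$

Let $S$ be the random walk with step density $\hat f$. It *stays* in a set until time $j$ if $S_1,\dots,S_j$ lie in that set. Let $\zeta$ be the first $j\ge1$ with $S_j\ge\ell$, and let $\chi$ be the first $j\ge1$ with $S_j\le-L+\delta$. We use the following classical facts; see [15, 20, 24].

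**(W1)** By the Komlós–Major–Tusnády theorem, $S$ can be coupled with Brownian motion so that, outside an event of negligible probability, they stay within $\delta/10$ of each other until time $L^3$.

**(W2)** The density of $S_j$ is at most $C/\sqrt j$. The total variation distance at time $j$ between the walk from $x$ and Brownian motion from $x'$ is at most $C(1+|x-x'|)/\sqrt j$.

**(W3)** Overshoots of levels have uniformly exponential tails. Started at distance $u$ from a level, the walk avoids crossing it for $j$ steps with probability at most $C(1+u)/\sqrt j$. It gets to distance $L/2$ before crossing with probability at most $C(1+u)/L$.

Two consequences will also be referred to as (W3). The expected time spent within distance $u\ge1$ of a level before crossing it is at most $Cu^2$. By time reversal and (W2), the density at time $j$ of the walk killed at the level is at most $C(1+u)/j$ at distance $u$ from it.

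**(W4)** If $\phi$ is a bounded function of $(S_1,S_2,\dots)$, then $x\mapsto\mathbb E_x\phi$ is $C\|\phi\|_\infty$-Lipschitz, because $\hat f$ has bounded variation.

**Lemma 5.** *Let $\mathcal I$ be an interval with $I^-\subset\mathcal I\subset I^+$. The following hold uniformly in the starting point $x$.*

*(a) For $T/4\le j\le L^3$, the probability that the maximum of $S_1,\dots,S_j$ is in the right layer, or that their minimum is in the left layer, is at most $C\delta/L$.*

*(b) For $T\le j\le L^3$, the kernel $q^-_j(x,\cdot)$ of the walk killed outside $I^-$ is within $L^{-1/3}$ of $q_j(x,\cdot)$ in total variation.*

*(c) For $j\le T$, $\ \mathbb E_x[h(S_j);S\text{ stays in }\mathcal I]=\lambda_jh(x)+O(\delta/L)$.*

*(d) Started from $\mu$, the walk exits $\mathcal I$ through a given end by time $j\le T$ with probability $\frac12(1-\lambda_j)+O(\delta/L)$.*

*Proof.* Part (a) follows from (W1), since the maximum and the minimum of Brownian motion on $[0,j]$ have densities at most $C/L$.

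For (b), use the coupling until time $j-\lceil L\rceil$. As in (a), the two survival events up to that time differ with probability at most $C\delta/L$. Up to a negligible event, killing in the remaining steps requires being within $2\delta\sqrt L$ of an endpoint at that time, which has probability at most $C\delta/\sqrt L$. Ignoring this killing, (W2) couples the final positions with an error $C\delta/\sqrt L$.

For (c) and (d), the coupling bounds the quantity above and below, up to $O(\delta/L)$, by its Brownian analogues in intervals whose endpoints are moved by $O(\delta)$. Such a move changes $h$ uniformly, $\mu$ in total variation, and $\lambda_j$ by $O(\delta/L)$. For Brownian motion and the sine function of the new interval, the formulas are exact. ∎

For $x<\ell$, let $R(x)=\mathbb E_xS_\zeta-x=\ell-x+O(1)$. Then $R(S_j)\mathbf 1_{\{\zeta>j\}}$ is a martingale. Let $\tilde h(x)=-\frac4\pi\sin(\pi x/L)$ for all real $x$, and put $U_j(x)=\mathbb E_x[\tilde h(S_j);\zeta>j]$.

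**Lemma 6.** *(a) For $x$ in the right layer and $L\le j\le T$,*
$$
\mathbb E_x[h(S_j);\chi\wedge\zeta>j]=\frac{4\lambda_j}LR(x)+O(\delta^2L^{-3/2}).
$$
*(b) For $j\le T$ we have $U_j=\lambda_jh+O(\delta/L)$ on $I^+$. In the left layer,*
$$
U_j(x)=\bar U_j(x)+O(\delta^2L^{-3/2}),\qquad\text{where }\ \bar U_j(x)=U_j(-L)+\frac{4\lambda_j}L(x+L).
$$

*Proof.* Let $i=\lfloor L\rfloor$. In (a) we have $\mathbb P_x(\zeta>i)\le C\delta/\sqrt L$, and paths going below $-2\delta\sqrt L$ before time $i$ contribute negligibly. On $[-2\delta\sqrt L,\ell)$ we have $h=4R/L+O(\delta/L)$. By the Markov property and Lemma 5(c), the left side is therefore
$$
\frac{4\lambda_{j-i}}L\,\mathbb E_x[R(S_i);\zeta>i]+O(\delta^2L^{-3/2}).
$$
This proves (a).

For (b), an expansion of the characteristic function gives
$$
\tilde h_j(x):=\mathbb E_x\tilde h(S_j)=-\frac4\pi\lambda_j'\sin(\pi x/L+\vartheta_j),
$$
with $\lambda'_j=\lambda_j+O(1/L)$ and $\vartheta_j=O(1/L)$. The difference $V_j=\tilde h_j-U_j$ equals $\mathbb E_x[\tilde h_{j-\zeta}(S_\zeta);\zeta\le j]$, which is $O(\delta/L)$ for all $x<\ell$. This gives the first claim.

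In the left layer, $V_j$ is negligible if $j\le i$. Otherwise it equals $\mathbb E_x[V_{j-i}(S_i);S_i<\ell]$ up to a negligible error, so by (W2) its oscillation is $O(\delta^2L^{-3/2})$. Linearizing $\tilde h_j$ at $-L$ finishes the proof. ∎

We allow individuals to carry a *color* from a fixed finite set, which has no effect on the dynamics. Colors are inherited, except in finitely many prescribed *marking generations*. In these, each newborn independently draws a new color from a law depending on its deme and its inherited color. A *site* is a pair (deme, color). Along a line of descent, the site is a Markov chain $Y$, independent of $S$. We write $Q^j$ for its kernel over the $j$ generations under consideration.

The *weight* of an individual $u$ is $e^{X_u}$. The measure $w_j$ on $\mathbb R\times\{\text{sites}\}$ puts the weight of each individual of generation $j$ at its position and site. The *free process* is the branching random walk in which removed individuals go on reproducing. It contains the population.

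**Lemma 7.** *In the free process, let $\Sigma=\sum_{j\ge1}\sum_{|u|=j}e^{X_u}\phi_j(u)$, where $\phi_j$ is an integrable function of the line of descent up to generation $j$, and only finitely many $\phi_j$ are nonzero. Evaluate the $\phi_j$ along $(S,Y)$ started from $w_0$, and let $\Phi_j$ be the conditional expectation of $\sum_{i\ge j}\phi_i$ given the path up to time $j$. Then*
$$
\mathbb E\Sigma=\mathbb E_{w_0}\sum_j\phi_j,\qquad \operatorname{Var}\Sigma\le\sum_{j\ge1}\mathbb E_{w_0}\big[e^{S_j}\Phi_j^2\big].
$$

*Proof.* The first formula is the many-to-one formula. The $j$th increment of the Doob martingale of $\Sigma$ is $\sum_{|u|=j}e^{X_u}\Phi_j(u)$ minus its conditional mean. The terms of this sum are conditionally independent. So the increment has variance at most $\mathbb E\sum_{|u|=j}e^{2X_u}\Phi_j(u)^2$, and we apply the first formula to this. ∎

## 3. The individuals that stay in the strip

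### 3.1. The evolution of the weight

We often condition on some generation, call it generation $0$, and translate the positions so that the total weight is one. We then say that it is *normalized*.

Cut $\mathbb R$ into *bins* of width $e^{-\delta/4}$, which are translated along with the positions. For a signed measure $e$ on $\mathbb R\times\{\text{sites}\}$, let $\|e\|$ be the sum of $|e(\text{bin}\times\{\text{site}\})|$ over all bins and sites. If $e$ has bounded total variation and $g$ is $L^C$-Lipschitz in the position, then
$$
\Big|\int g\,de\Big|\le\|g\|_\infty\|e\|+O(e^{-c\delta}). \tag{5}
$$
For a measure $Z$ on sites, $\|Z\|$ is its total variation and $|Z|$ its total mass.

Suppose that generation $0$ is normalized. The total weight of the free process is a martingale, so the event $\mathcal O$ that it stays below $L^{5/4}$ forever has probability at least $1-L^{-5/4}$. On $\mathcal O$ nobody reaches $\ell$. Moreover, nobody to the right of $-L+\delta$ is removed, since a removal at $x$ requires weight at least $Ne^x$.

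The *modified population* follows the same rule as the population, except that it never removes a newborn to the right of $-L+\delta$. The two agree on $\mathcal O$. In either one, the expected number of newborns per generation is at most $2mNM^d$. Hence, during $L^3$ generations,
$$
\text{the individuals at or below }-L-\delta\text{ and their free descendants have negligible expected weight.} \tag{6}
$$

**Lemma 8.** *Let generation $0$ be normalized, and let $T\le j\le L^3$. There are a variable $\rho\ge0$ with $\mathbb E\rho\le C\delta/L$ and an event $\mathcal G\subset\mathcal O$ of probability at least $1-2L^{-5/4}$ on which*
$$
w_j=w_0(q_j^-\otimes Q^j)+w_j^\partial+e,\qquad |w_j^\partial|\le\rho,\qquad\|e\|\le e^{-c\delta}.
$$
*Here $w_j^\partial$ is the weight of those whose lines stayed in $I^+$ but not in $I^-$. If generation $0$ is divided into at most $L$ classes, the decomposition holds for the descendants of every class simultaneously.*

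*Proof.* Let $\rho$ be the free weight of the lines that stayed in $I^+$ but not in $I^-$. Lemma 5(a) bounds its mean. On $\mathcal O$, all free lines that stay in $I^-$ survive. By Lemma 7, their weight in a given bin and site has variance at most $je^{-\delta}$. There are at most $L^Ce^{\delta/4}$ relevant triples of bin, site and class, so the sum of the standard deviations is negligible. Conclude with (6) and Markov's inequality. ∎

Write $W_j$ for the total weight of generation $j$, and define
$$
\hat Z_k=\int h(x-\log W_{kT})\,w_{kT}(dx,\cdot),\qquad z_k=\frac{|\hat Z_k|}{W_{kT}},\qquad \bar Z_k=\frac{\hat Z_k}{|\hat Z_k|}.
$$
The founders have normalized positions $-L/2+O(\log L)$, so $z_0\to4/\pi$. Let $\Omega_k$ be the event that $z_i\ge\delta^{-2}$ for all $i\le k$.

**Lemma 9.** *For fixed $t$, $\mathbb P(\Omega_{\lceil t/\eta\rceil})\to1$. If $z_k\ge\delta^{-2}$, then on the event $\mathcal G$ for the next block,*
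$$
\|\hat Z_{k+1}-\lambda\hat Z_kQ^T\|\le C\delta^2(\rho+\delta/L)\,|\hat Z_k|. \tag{7}
$$
*Consequently*
$$
\mathbb E\big[\|\bar Z_k-\bar Z_{k-i}Q^{iT}\|;\Omega_k\big]\le Ci\delta^3/L. \tag{8}
$$

*Proof.* Normalize generation $kT$. On $\mathcal G$, Lemmas 5 and 8 and (4) show that the new total weight $W$ satisfies
$$
cz_k\le W\le\min(L^{5/4},\,Cz_k+\rho).
$$
Thus $|\log W|\le\delta$, and shifting $h$ by $\log W$ changes it by $O(\delta/L)$. Lemma 5(c) now gives (7), and also $|\hat Z_{k+1}|\ge\lambda z_k/2$. Normalizing (7) and summing over blocks gives (8).

It also follows that $1/z_{k+1}\le C(1+\rho/z_k)$ on $\mathcal G$. Let $\Omega_k'$ be the intersection of $\Omega_k$ with the events $\mathcal G$ of the first $k$ blocks. Then $\mathbb E[1/z_k;\Omega_k']\le C(1+\delta^3/L)\le C$. By Markov's inequality,
$$
\mathbb P(\Omega'_k\setminus\Omega'_{k+1})\le2L^{-5/4}+\frac C{\delta^2}\cdot\frac\delta L\,\mathbb E[1/z_k;\Omega'_k]\le\frac C{\delta L}.
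$$
The sum over $O(L)$ blocks tends to zero. ∎

### 3.2. Local equilibrium

Divide the torus into $\lceil L^\gamma\rceil^d$ *boxes*, whose sides differ by at most one. A *type* is a pair (box, color). There are at most $CL^{1/20}$ types. A generation is *balanced* if, once it is normalized, its weight measure $w$ satisfies
$$
\|w-\mu\otimes\nu\|\le L^{-\gamma/4}
$$
for some probability measure $\nu$ on sites that is constant on each type and charges every deme.

**Proposition 10.** *Suppose that generation $j$ is preceded by $2L^{1-\gamma}$ blocks without marking. Let $k=\lfloor j/T\rfloor-\lceil\log L/(10\pi^2)\rceil$. On $\Omega_k$, outside an event of probability at most $L^{-\gamma/2}$, generation $j$ is balanced with $\|\nu-\bar Z_k\|\le L^{-\gamma/4}$, and $W_j=(1+o(1))\lambda_{j-kT}|\hat Z_k|$.*

*Proof.* Normalize generation $kT$ and put $r=j-kT$, so that $\lambda_r$ is of order $L^{-1/20}$. By Lemma 8, Lemma 5(b) and (4), outside an event of probability $L^{-1/2}$,
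$$
\|w_j-\lambda_r\,\mu\otimes\hat Z_kQ^r\|\le CL^{-1/5}.
$$
The main term has mass at least $c\delta^{-2}L^{-1/20}$, and normalizing it shifts $\mu$ by $O(\log L)$. So the normalized weight is within $L^{-1/7}$ of $\mu\otimes\bar Z_kQ^r$, and the claim about $W_j$ holds.

Let $i=\lceil L^{1-\gamma}\rceil$. By (8), $\|\bar Z_k-\bar Z_{k-i}Q^{iT}\|\le L^{-\gamma/3}$ outside an event of probability $C\delta^3L^{-2\gamma/3}$. Moving the starting deme by $u$ changes $Q^{iT}$ by at most $C|u|/\sqrt{iT}$ in total variation. Hence applying $Q^r$ to $\bar Z_{k-i}Q^{iT}$, or averaging it over boxes, changes it by at most $CL^{-\gamma/2}$. Take $\nu$ to be this average. ∎

## 4. The individuals removed by selection

In this section and the next, generation $0$ is normalized and balanced, and no marking occurs in the following block. We identify measures on sites with piecewise constant densities on $\mathbb T\times\{\text{colors}\}$. Let $\omega(y)$ be the $\nu$-mass of deme $y$. For a type $\mathfrak t$, let $\nu(\mathfrak t)$ be its mass, and let $\nu_{\mathfrak t}=M^d\omega$ be the density of all colors together on its box.

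A deme is *interior* if it is more than $\delta L$ away from every other box. The remaining demes form a fraction $O(\delta L^{\gamma-1/2})$ of each box. The probability that $Y$ travels a distance $\delta L$ during a block is negligible.

### 4.1. Comparison with a deterministic front

Let $F_j(x,y)$ be $e^x$ times the number of individuals of generation $j$ in deme $y$ at or above $x$. Define $H_j(x,y)$ in the same way from the newborns that are removed. The integrals of these functions over $x$ are the corresponding weights. Let $\mathcal P$ be the transition operator of position and deme under $(S,Y)$, acting on densities. The selection rule reads
$$
F_{j+1}=(\mathcal PF_j+\epsilon_j)\wedge Ne^x,\qquad H_{j+1}=(\mathcal PF_j+\epsilon_j-Ne^x)_+,
$$
where $\epsilon_j$ is a centered noise. The number of newborns at or above $x$ is a sum of conditionally independent indicators, and has mean at most $e^{-x}$. Therefore $\mathbb E|\epsilon_j(x,y)|\le e^{x/2}$.

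Define a deterministic front on $\mathbb R$ by $F_0^*=\mu$ and
$$
F^*_{j+1}=\mathbf 1_{\{x<-\delta\}}\big((\hat f*F_j^*)\wedge Ne^x\big),\qquad H^*_{j+1}=(\hat f*F_j^*-Ne^x)_+.
$$
Since $F_j^*\le1\wedge Ne^x$, we have $H_j^*\le mNe^x\mathbf 1_{\{x\le-L\}}$.

The function $F_j^*$ is the density of the walk started from $\mu$, killed above $-\delta$, and also killed with certain probabilities below $-L$. The function $H_j^*$ records the second kind of killing. A walk killed in this way has left $I^-$ through its left end. Conversely, up to negligible mass, a walk that has left $(-L-\delta,-\delta)$ through its left end has been killed in this way, because $F_j^*\le Ne^x$. Lemma 5(d) and summation by parts give
$$
\sum_{i\le j}\int H_i^*=\frac{1-\lambda_j}2+O\Big(\frac\delta L\Big),\qquad \sum_{j\le T}\frac{4}{L\lambda_j}\int H_j^*=\eta+O\Big(\frac\delta{L^2}\Big). \tag{9}
$$

For $0<\omega\le1$, put $F_j^\omega(x)=\omega F_j^*(x-\log\omega)$ and $H_j^\omega(x)=\omega H_j^*(x-\log\omega)$. These satisfy the same recursion, with the cutoff moved to $\log\omega-\delta$. Let $H_j'$ be the analogue of $H_j$ for the modified population, counting only lines that have not reached $\ell$.

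**Lemma 11.** *We have*
$$
\mathbb E\sum_{j\le T}\sum_y\int\big|H'_j(x,y)-H_j^{\omega(y)}(x)\big|\,dx\le CL^{-\gamma/4}.
$$

*Proof.* Fix a box $\mathsf B$, on which $\omega(y)=\omega$. For all demes $y$, put
$$
\Delta_j(x,y)=\mathbb E\big(F_j^\omega(x)-F_j(x,y)\big)_+,\qquad \Delta_j'(x,y)=\mathbb E\big(H_j^\omega(x)-H_j(x,y)\big)_+.
$$
For real numbers $a,b,r$,
$$
(a\wedge r-b\wedge r)_++\big((a-r)_+-(b-r)_+\big)_+=(a-b)_+.
$$
Therefore
$$
\Delta_{j+1}+\Delta'_{j+1}\le\mathbf 1_{\{x<-\delta\}}\big(\mathcal P\Delta_j+e^{x/2}\big). \tag{10}
$$
Let $\iota_{\mathsf B}=\sum_{y\in\mathsf B}\int\Delta_0\,dx$. The function $F_0$ is the convolution of $w_0$ with $e^x\mathbf 1_{\{x\le0\}}$. Using balance, (5) and $\sum_y\omega(y)|\log\omega(y)|\le\log M^d$, we get
$$
\sum_{\mathsf B}\iota_{\mathsf B}\le CL^{-\gamma/4}. \tag{11}
$$

Multiply (10) by the probability that $Y$, started from $y$, visits an interior deme of $\mathsf B$ in the time remaining until $T$. Integrate over $x$ and sum over $y$ and $j$. The terms $\Delta_j$ telescope, and we find that the total of the $\Delta_j'$ over the interior of $\mathsf B$ is at most $\iota_{\mathsf B}+O(e^{-c\delta})$. Now sum over boxes, add the demes that are not interior, and use $H'=H$ on $\mathcal O$. This gives
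$$
\mathbb E\sum_{j,y}\int\big(H_j^{\omega(y)}-H_j'\big)_+\le CL^{-\gamma/4}.
$$

For the other sign, compare total masses. Every line counted by $H'$ has $\chi\le T$ and $\chi<\zeta$, and each line is removed at most once. Hence
$$
\mathbb E\sum_{j,y}\int H_j'\le\mathbb P_{w_0}(\chi\le T,\ \chi<\zeta)\le\frac{1-\lambda}2+CL^{-\gamma/4},
$$
by (W4), (5) and Lemma 5(d). By (9), the total mass of the $H_j^{\omega(y)}$ is $\frac12(1-\lambda)+O(\delta/L)$. The lemma follows. ∎

### 4.2. Selection ignores ancestry

**Lemma 12.** *Let $i,i'$ be individuals of generation $0$ in the same deme and bin. There is an event $\mathcal X$, determined by their children and some independent randomness, with two properties. Interchanging the two broods, together with all their descendants, preserves the law of the process restricted to $\mathcal X$. The expected weight of the two broods on $\mathcal X^c$ is at most $Ce^{-\delta/4}e^{X_i}$.*

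*Proof.* Accept a child of $i$ born at $x$ with probability $\big(f(x-X_i)\wedge f(x-X_{i'})\big)/f(x-X_i)$, and symmetrically for $i'$. Let $\mathcal X$ be the event that all $2m$ children are accepted. Given $\mathcal X$, the two broods are independent and identically distributed, and selection does not depend on parentage. The last claim follows from the bounded variation of $f$ and $\hat f$. ∎

We use this in the following way. Suppose that numbers $V_i$ satisfy $|V_i|\le Be^{X_i}$ with $B\le L$, and that $e^{-X_i}|V_i-V_{i'}|$ is uniformly negligible for $i,i'$ in the same deme and bin. Writing $\mathsf B(\mathfrak t)$ for the box of the type $\mathfrak t$, the definition of balance gives
$$
\sum_{\mathfrak t}\Big|\sum_{i\in\mathfrak t}V_i-\frac{\nu(\mathfrak t)}{\nu(\mathsf B(\mathfrak t))}\sum_{i\in\mathsf B(\mathfrak t)}V_i\Big|\le CBL^{-\gamma/4}+O(e^{-c\delta}). \tag{12}
$$

### 4.3. The logarithmic drift

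Define
$$
\mathrm{Loss}_{\mathfrak t}=\lambda^{-1}\,\mathbb E\sum_ue^{X_u}U_{T-|u|}(X_u).
$$
The sum is over the newborns removed from the modified population in generations $1,\dots,T$ that descend from type $\mathfrak t$ and whose lines have not reached $\ell$.

**Proposition 13.** *There is a number $\beta_1=O(\delta/L)$, not depending on the configuration, such that*
$$
\sum_{\mathfrak t}\big|\mathrm{Loss}_{\mathfrak t}-\nu(\mathfrak t)(\beta_1+\eta\log\nu_{\mathfrak t})\big|\le L^{-1-c}.
$$

*Proof.* Removals below the left layer contribute negligibly, by the count that gave (6). In the layer, $|U_j|\le C\delta/L$. Let $V_i$ be the contribution of the descendants of $i$ that are removed in the layer. Given the children of $i$, the expected weight removed from their descendants is at most their own weight. So Lemma 12 shows that (12) applies with $B=C\delta/L$. It therefore suffices to treat all the colors of a box together.

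We may attribute each removal to the box where it occurs, instead of the box of the ancestor. This costs $C\delta/L$ times the probability that $Y$, started from $w_0$, leaves its box, and that probability is $O(L^{-\gamma/4})$.

Next replace $U_j$ by the affine function $\bar U_j$ of Lemma 6(b). Since $(e^x\bar U_j(x))'=e^x\bar U_j(x+1)$, the loss in deme $y$ becomes
$$
\lambda^{-1}\,\mathbb E\sum_j\int H_j'(x,y)\,\bar U_{T-j}(x+1)\,dx.
$$
By Lemma 11, replacing $H_j'$ by $H_j^{\omega}$, with $\omega=\omega(y)$, costs $O(\delta L^{-1-\gamma/4})$ in total. After a change of variable, what remains is
$$
\frac\omega\lambda\sum_j\int H_j^*(x)\bar U_{T-j}(x+1)\,dx+\omega\log\omega\sum_j\frac4{L\lambda_j}\int H_j^*.
$$
The first sum is a constant of size $O(\delta/L)$, and the second is given by (9). Finally, $\log\omega=\log\nu_{\mathfrak t}-\log M^d$. ∎

## 5. The individuals that reach the right layer

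### 5.1. The contribution of one family

For the free process started from one individual at $0$, the total weight tends to zero, and the derivative martingale $-\sum_{|u|=j}X_ue^{X_u}$ converges almost surely to a limit $D\ge0$. Theorem 2.2 of Buraczewski, Iksanov and Mallein [12], whose hypotheses follow from ours, states that $\mathbb E[D;D\le x]-\log x$ has a finite limit and that $x\mathbb P(D>x)\to1$. Hence, for a constant $c_D$,
$$
\mathbb E[D\wedge x]=\log x+c_D+o(1),\qquad x\to\infty. \tag{13}
$$

Call $v$ a *pioneer* if $1\le|v|\le T$, $v$ is in the right layer, and its line stayed in $I^-$ until the previous generation. Let $D_v$ be the derivative martingale limit of its free descendants, with positions measured from $X_v$. Given the pioneers, the $D_v$ are independent copies of $D$. Put
$$
b_v=\frac{4e^{X_v}}{L\lambda_{|v|}},\qquad D_v'=\lim_{j\to\infty}\sum_ue^{X_u-X_v}R(X_u),
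$$
where $u$ runs over the free descendants of $v$ in generation $j$ whose lines have not reached $\ell$. On $\mathcal O$ we have $D_v'=D_v$.

Let $\Gamma_{\mathfrak t}=\sum b_vD_v'$, summed over the pioneers descended from type $\mathfrak t$. Define
$$
\Xi_{\mathfrak t}=\lambda^{-1}\sum_ue^{X_u}h(X_u)-\hat Z_0(\mathfrak t),\qquad \mathcal E_{\mathfrak t}=\Xi_{\mathfrak t}-\Gamma_{\mathfrak t}.
$$
Here $u$ runs over the members of generation $T$ of the modified population that descend from $\mathfrak t$ and whose lines stayed in $I^+$.

**Lemma 14.** *We have $\mathbb E\mathcal E_{\mathfrak t}^2\le\delta^CL^{-5/4}$. There is a number $\beta_2=O(\delta/L)$, not depending on the configuration, such that*
$$
\sum_{\mathfrak t}\big|\mathbb E\mathcal E_{\mathfrak t}-\nu(\mathfrak t)(\beta_2-\eta\log\nu_{\mathfrak t})\big|\le L^{-1-c}.
$$

*Proof.* We divide the lines into three classes and apply Lemma 7 to each. By (W3), times at which $S_j<-\delta$ contribute negligibly to the variance bounds. In the right layer we have $e^{S_j}\le L^{5/4}$, and the expected number of visits before $\zeta$ is at most $C\delta^2$ from any starting point.

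*Lines that stay in $I^-$.* Their sum has mean $\lambda\hat Z_0(\mathfrak t)+O(\delta/L)$ and negligible variance.

*Lines that visit the left layer.* Their sum is nonnegative and at most its free analogue, which has mean $O(\delta/L)$. At a visit to the right layer before $\chi$, we have $\Phi_j\le C\delta^2/L^2$ by (W3) and Lemma 5(c). At a visit after $\chi$, we have $\Phi_j\le C\delta/L$, and such a visit occurs before leaving $I^+$ with probability at most $C\delta/L$. So the second moment is at most $\delta^CL^{-7/4}$.

*The remaining lines.* These descend from pioneers and are never removed. We compare their sum with $\lambda\Gamma_{\mathfrak t}$. Let $\tau$ be the exit time of $I^-$, and let $\mathcal R$ be the event that $\tau\le T$ and $S_\tau$ is in the right layer. For one large $i>T$, take
$$
\phi_T=\mathbf 1_{\mathcal R}\,h(S_T)\mathbf 1_{\{\chi\wedge\zeta>T\}},\qquad \phi_i=-\mathbf 1_{\mathcal R}\,\frac{4\lambda_{T-\tau}}LR(S_i)\mathbf 1_{\{\zeta>i\}}.
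$$
The mean is $O(\delta/L)$, and $|\Phi_j|\le C\delta/L$ at every visit to the right layer. If moreover $j<\chi$ and $j\le(\tau+L)\wedge(T-L)$, Lemma 6(a) gives $|\Phi_j|\le C\delta^2L^{-3/2}$.

Any other visit requires one of three events: $\tau\in(T-2L,T]$, or $\zeta>\tau+L$, or $\chi<\zeta$. On $\mathcal R$, each has probability at most $C\delta/\sqrt L$, by (W2) and (W3). The expected number of these other visits is thus at most $C\delta^3/\sqrt L$, and the variance is at most
$$
CL^{5/4}\big(\delta^6L^{-3}+\delta^5L^{-5/2}\big).
$$
This bound is uniform in $i$, so we may let $i\to\infty$. The first claim follows, and the martingales defining $\Gamma_{\mathfrak t}$ converge in $L^2$.

We turn to the mean. In $\Xi_{\mathfrak t}$, replace $h$ by $\tilde h$ and include all lines that have not reached $\ell$. By Lemma 5(a) and (6), this changes the means by $O(\delta^2/L^2)$ in total. An individual at $x$ in generation $j$ would contribute $e^xU_{T-j}(x)$ on average if there were no further removals. Hence, up to that error,
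$$
\mathbb E\mathcal E_{\mathfrak t}=\int_{\mathbb R\times\mathfrak t}\Big(\frac{U_T(x)}\lambda-h(x)-\mathbb E_x\Big[\frac{4R(S_\tau)}{L\lambda_\tau};\mathcal R\Big]\Big)\,dw_0-\mathrm{Loss}_{\mathfrak t}.
$$
The integrand is bounded and Lipschitz, and it is $O(\delta/L)$ on $I^+$. By (5) and (6), we may replace $w_0$ by $\mu\otimes\nu$ at a total cost $O(\delta L^{-1-\gamma/4})$. Proposition 13 finishes the proof. ∎

### 5.2. The evolution over one block

We compare the population with a colored version of $Z^\varepsilon$, which we call the *continuum model*. Take $\varepsilon=e^{-\delta}$, let $A=A_N\to\infty$ with $A\le\delta$, and keep only the atoms with $\varepsilon<z\le A$. Each color evolves by $\varepsilon^sP_s$. The point mass created by an atom at $y$ has color $\mathsf c$ with probability $Z(y,\mathsf c)/Z(y)$, where $Z(y)$ is the total density.

Let $\tilde Z_s$ be this process started from $Z$, and let $\mathcal U_s$ be its semigroup. The measure $\tilde Z_s-\varepsilon^sP_sZ$ is nonnegative and has expected mass $(A^s-\varepsilon^s)|Z|$. Thus
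$$
\mathbb E\|\tilde Z_s-P_sZ\|\le C\delta s|Z|,\qquad s\le1/\delta. \tag{14}
$$

Our test functions are
$$
G(Z)=\langle Z^{\otimes n},\Psi\rangle\,e^{-\langle Z,\psi\rangle},\qquad|\Psi|\le\psi^{\otimes n}, \tag{15}
$$
where $\psi\ge0$ depends only on location and $\Psi$ may depend on colors. Let $\mathbf e_a$ be the unit mass at $a=(y,\mathsf c)$, and let $\partial_a$ be the derivative in that direction. For $0\le j\le2$,
$$
|\partial_{a_1}\cdots\partial_{a_j}G(Z)|\le C\,\psi(a_1)\cdots\psi(a_j)\,e^{-\langle Z,\psi\rangle/2}. \tag{16}
$$
This remains true for signed $Z$ with $\langle Z_-,\psi\rangle\le1$.

Call $G$ *$K$-regular* if $\psi\le K$, $|\nabla\psi|\le K\psi$ and $|\nabla\Psi|\le K\psi^{\otimes n}$. In that case, differentiating the left side of (16) in a location costs a factor $CK$. In particular, $G$ is $CK^2$-Lipschitz for the bounded Lipschitz distance.

**Proposition 15.** *There is a deterministic $\beta=\log\lambda+O(\delta/L)$ such that the measures*
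$$
Z_k=\frac{\pi}{4\sqrt NM^d}\,e^{-k\beta}\hat Z_k
$$
*have the following property. Suppose that generation $kT$ is balanced and that no marking occurs in the next block. If $2\le K\le L^{1/10}$, $|Z_k|\le K$ and $G$ is $K$-regular, then*
$$
\big|\mathbb E[G(Z_{k+1})\mid\text{generation }kT]-\mathcal U_\eta G(Z_k)\big|\le K^CL^{-1-c}+o(1/L),
$$
*uniformly in $G$ and in the configuration.*

*Proof.* The continuum model commutes with multiplication by constants. Replacing $K$ by $2K^2$, we may thus assume that $k=0$, that generation $0$ is normalized, and that $Z_0=\hat Z_0$. Write $\approx$ for equality up to the permitted error. Put $Z'=P_\eta\hat Z_0$ and $Z^+=\hat Z_1/\lambda$, and choose a point $a_{\mathfrak t}$ of each type.

*Step 1: reduction to types.* By the local limit theorem, every signed measure $Z$ on sites satisfies
$$
\|ZQ^T-P_\eta Z\|\le C\|Z\|/L. \tag{17}
$$
We have $\|\hat Z_0-\nu\|\le CL^{-\gamma/4}$. Both flows preserve constants, so only the part of $\nu$ near the faces of the boxes contributes to $\nu Q^T-P_\eta\nu$. It follows that $\|\hat Z_0Q^T-Z'\|\le CL^{-1-\gamma/4}$. In the same way, $\|P_s\hat Z_0-\nu\|\le CL^{-\gamma/4}$ for $s\le\eta$.

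Now work on $\mathcal G$. The function $g=h(\cdot-\log W_T)-h$ is $O(\delta/L)$, and $\int gh=-\frac12\int g^2$, so $\int g\mu=O(\delta^2/L^2)$. The main term in Lemma 8 is within $CL^{-\gamma/4}$ of $\lambda\mu\otimes\nu Q^T$. Hence omitting the shift in the definition of $\hat Z_1$ costs at most $C(\delta/L)(\rho+L^{-\gamma/4})$.

After this omission, Lemmas 5(c) and 8 express $Z^+-\hat Z_0Q^T$ as a sum of contributions of the types, with total variation $O(\rho+\delta/L)$. Up to negligible errors, the contribution of $\mathfrak t$ has mass $\Xi_{\mathfrak t}$ and lies within distance $CL^{-\gamma}$ of $a_{\mathfrak t}$. The negative parts total $O(\delta/L)$. Therefore
$$
\mathbb EG(Z^+)\approx\mathbb E\Big[G\Big(Z'+\sum_{\mathfrak t}\Xi_{\mathfrak t}\mathbf e_{a_{\mathfrak t}}\Big);\mathcal G\Big].
$$

*Step 2: linearization.* Let $\mathcal E=\sum|\mathcal E_{\mathfrak t}|$ and $\Gamma=\sum\Gamma_{\mathfrak t}$. We have $\mathbb E\Gamma\le C\delta/L$, and $\mathbb E\mathcal E^2\le L^{-9/8}$ by Lemma 14. By the Cauchy–Schwarz inequality, $\mathbb E[\mathcal E(\Gamma\wedge1)]$ and $\mathbb E[\mathcal E;\mathcal G^c]$ are at most $L^{-1-c}$. Put $g_{\mathfrak t}(u)=G(Z'+u\mathbf e_{a_{\mathfrak t}})-G(Z')$. Taylor's formula and (16) give
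$$
\mathbb EG(Z^+)\approx\mathbb EG\Big(Z'+\sum_{\mathfrak t}\Gamma_{\mathfrak t}\mathbf e_{a_{\mathfrak t}}\Big)+\sum_{\mathfrak t}g'_{\mathfrak t}(0)\,\mathbb E\mathcal E_{\mathfrak t}. \tag{18}
$$

*Step 3: the jumps.* By the overshoot bound, pioneers above $\frac12\log L$ contribute at most $L^{-1-c}$ to $\mathbb E\Gamma$. We discard them, and then replace $D_v'$ by $D_v$. For the remaining pioneers, $e^{-2\delta}\le b_v\le CL^{-1/2}$, and Lemma 7 gives $\mathbb E(\sum b_v)^2\le CL^{-3/2}$.

By (16) and induction, the effect on $G$ of adding point masses $u_v$ together differs from the sum of their separate effects by at most $CK^2\sum_{v\ne v'}(u_v\wedge1)(u_{v'}\wedge1)$. By (13), $\mathbb E[bD\wedge1]\le C\delta b$ when $e^{-2\delta}\le b\le1$. So the first term on the right of (18) is
$$
\approx G(Z')+\mathbb E\sum_vg_{\mathfrak t(v)}(b_vD_v).
$$

For $g=g_{\mathfrak t}$ and $r>0$, let
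$$
\mathcal I_rg=\int_0^\infty\big(g(u)-ug'(0)\mathbf 1_{\{u\le r\}}\big)\frac{du}{u^2}=\mathcal I_1g-g'(0)\log r.
$$
We have $g(u)=-\int_0^\infty g''(x)(u\wedge x)\,dx$, and hence $\mathcal I_1g=-\int g''(x)(1+\log x)\,dx$. Using (13), the bound (16) on $g''$, and dominated convergence, we find that
$$
\mathbb Eg(bD)=b\Big(\mathcal I_1g+g'(0)(c_D-1-\log b)+o(1)\,\psi(a_{\mathfrak t})e^{-\langle Z',\psi\rangle/2}\Big),
$$
uniformly as $bK\to0$.

By (W4), (5) and Lemma 5(d), the sum of $b_v$ over the pioneers of type $\mathfrak t$ has mean $\eta\nu(\mathfrak t)$, with errors totalling at most $L^{-1-c}$. This is the same computation as in (9). Likewise, the sum of $b_v(c_D-1-\log b_v)$ has mean $\beta_3\nu(\mathfrak t)$ with such errors, where $\beta_3=O(\delta/L)$ does not depend on the configuration. The terms $o(1)$ are within the permitted error, because $xe^{-x/2}$ is bounded. With Lemma 14 and (18), we obtain
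$$
\mathbb EG(Z^+)\approx G(Z')+\eta\sum_{\mathfrak t}\nu(\mathfrak t)\,\mathcal I_{\nu_{\mathfrak t}}g_{\mathfrak t}+(\beta_2+\beta_3)\sum_{\mathfrak t}\nu(\mathfrak t)g'_{\mathfrak t}(0). \tag{19}
$$
Set $\beta=\log\lambda+\beta_2+\beta_3$, so that $Z_1=e^{-\beta_2-\beta_3}Z^+$. By Taylor's formula and (7), passing from $Z^+$ to $Z_1$ cancels the last term of (19).

*Step 4: the continuum model.* Apart from the heat flow, its generator is
$$
\mathcal JG(Z)=\int_{\mathbb T}dy\int_\varepsilon^A\frac{dz}{z^2}\sum_{\mathsf c}\frac{Z(y,\mathsf c)}{Z(y)}\Big[G\big(Z+zZ(y)\mathbf e_{y,\mathsf c}\big)-G(Z)-\mathbf 1_{\{z\le1\}}zZ(y)\,\partial_{y,\mathsf c}G(Z)\Big].
$$
In $\mathcal JG(\nu)$, extending the integral to all $z>0$ costs $C/A$ plus a negligible amount. Substitute $u=z\nu(y)$. Then replace $y$ by the chosen point of its box and the base point $\nu$ by $Z'$, which costs $K^CL^{-c}$. The result is the middle sum in (19). Thus
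$$
\mathbb EG(Z_1)\approx G(Z')+\eta\mathcal JG(\nu).
$$

On the other hand, Dynkin's formula gives
$$
\mathcal U_\eta G(Z_0)=G(Z')+\int_0^\eta\mathbb E\,\mathcal J(G\circ P_{\eta-s})(\tilde Z_s)\,ds.
$$
The quotient $(G(Z+u\mathbf e_a)-G(Z))/u$ and its derivative with respect to $\log u$ are $O(K)$, and the quotient is $CK^2$-Lipschitz in $Z$. Since $\int_\varepsilon^Adz/z\le2\delta$, it follows that
$$
|\mathcal JG(Z)-\mathcal JG(\nu)|\le C\delta K^2\|Z-\nu\|.
$$
The same holds for $G\circ P_{\eta-s}$, and $\mathbb E\|\tilde Z_s-\nu\|\le CL^{-\gamma/4}$ by (14) and Step 1. Finally, regularity shows that $P_{\eta-s}$ changes $\psi$ and $\Psi$ by at most $CKL^{-1/2}\psi$ and $CKL^{-1/2}\psi^{\otimes n}$. This changes $\mathcal JG(\nu)$ by at most $C\delta K^2L^{-1/2}$. Hence $\mathcal U_\eta G(Z_0)\approx G(Z')+\eta\mathcal JG(\nu)$ as well. ∎

## 6. Convergence to the stochastic heat equation

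### 6.1. Proof of Proposition 1

The moment bounds and the martingale argument below follow [6, 22]. Fix $p=1+1/(d+1)$. Let $Z^{\varepsilon,r}$ be defined by (3), using only the atoms with $\varepsilon<z\le r$ and the factor $(\varepsilon/r)^t$. It solves the mild form of (2) with fully compensated noise.

For $p\le2$, the $p$th moment of a compensated Poisson integral is at most $C$ times the expected integral of the $p$th power of the absolute value of its integrand. Hence
$$
\mathbb E|Z^{\varepsilon,r}(s,x)-P_sZ^{\rm in}(x)|^p\le Cr^{p-1}\int_0^s\!\!\int p_{s-u}(x-y)^p\,\mathbb EZ^{\varepsilon,r}(u,y)^p\,dy\,du.
$$
We have $\int p_s^p\le Cs^{-1/2}$ for $s\le t$. Picard iteration therefore gives, for every bounded initial function and uniformly in $\varepsilon$, $x$ and $s\le t$,
$$
\mathbb E|Z^{\varepsilon,r}(s,x)-P_sZ^{\rm in}(x)|^p\le C_r\|Z^{\rm in}\|^p_\infty,\qquad\text{with }\ C_r\to0\text{ as }r\to0. \tag{20}
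$$
If we integrate over $x$ before iterating, we find that the solution started from a point mass has $\mathbb E\|Z^{\varepsilon,r}(s)\|_p^p$ bounded uniformly in $\varepsilon$, for each $s>0$.

As $\varepsilon$ decreases, $Z^{\varepsilon,r}(t,x)$ is a martingale, so it converges in $L^p$. With probability $e^{-t/r}$ no atom before time $t$ exceeds $r$, and then $Z^\varepsilon=r^tZ^{\varepsilon,r}$. This proves the convergence of $Z^\varepsilon$. For $r<1$ we have $Z^\varepsilon\ge r^tZ^{\varepsilon,r}$. So (20) gives $\mathbb P(Z(t,x)=0)\le CC_r$, and this probability is zero.

Fix $r>0$ and condition on the atoms larger than $r$. Specify which of them a polymer uses, and restrict its locations at finitely many times to dyadic cubes. The corresponding part of (3) is a nonnegative martingale as $\varepsilon$ decreases, so it converges. Thus the proposition holds if mergers are allowed only at atoms larger than $r$. It remains to show that two polymers are unlikely to share a smaller atom.

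Let $\varpi_i(s,y)$ be the density of polymer $i$ at time $s$, given the atoms and its endpoint. If an atom $(s,y,z)$ is added, the polymer uses it with probability $z\varpi_i/(1+z\varpi_i)$. By Mecke's formula and the inequality $2ab\le a^2+b^2$, the expected number of shared atoms with $z\le r$ is at most
$$
\mathbb E\int_0^t\!\!\int_{\mathbb T}\int_0^r\frac{\varpi_1^2}{(1+z\varpi_1)^2}\,dz\,dy\,ds\le\int_0^t\mathbb E\Big[1\wedge r^{p-1}\!\int\varpi_1(s,y)^p\,dy\Big]ds.
$$
If the endpoint is $x$, then $Z^\varepsilon(t,x)\varpi_1(s,y)$ is the product of $Z^\varepsilon(s,y)$ and an independent solution run backward from a point mass at $x$. The two moment bounds and the positivity of $Z$ show that $\int\varpi_1^p\,dy$ is tight as $\varepsilon\to0$, for each $s<t$. So the right side tends to zero when $\varepsilon\to0$ and then $r\to0$. ∎

### 6.2. Comparison by duality

Fix $t$, and let $A_N\to\infty$ so slowly that $A+A^t(1+C_A)\le\delta$. Start the continuum model $\tilde Z$ from the measure $Z_0$ of Proposition 15, whose density is $(1+o(1))Z^{\rm in}$ uniformly. With probability tending to one, the total density of $\tilde Z$ on $[0,t]$ is $(1+o(1))Z^\varepsilon$, and its polymer laws are within a factor $1+o(1)$ of those in Section 1.3.

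Fix finitely many marking times $s\in(0,t)$, with corresponding generations $\lceil sT_N\rceil$. The marking laws may depend on location through a fixed finite partition of $\mathbb T$ into cubes. In the continuum model, a marking divides the mass among the new colors according to these laws. Fix also times $t_1,\dots,t_r\in(0,t]$. We call all these times, together with $t$, *special*. Write $Z[s]=Z_{\lceil s/\eta\rceil}$.

**Proposition 16.** *There is $\alpha>0$ such that*
$$
\mathbb E\Big[G(Z[t])\prod_ie^{-\langle Z[t_i],\varphi_i\rangle}\Big]-\mathbb E\Big[G(\tilde Z_t)\prod_ie^{-\langle\tilde Z_{t_i},\varphi_i\rangle}\Big]\longrightarrow0,
$$
*uniformly over $G$ of the form (15) with $\psi\le L^\alpha$, and over functions $0\le\varphi_i\le L^\alpha$ on $\mathbb T$.*

*Proof.* Let $V_k(Z)$ be the expectation of the factors belonging to times after $k\eta$, for the continuum model started from $Z$ at time $k\eta$. For $k=\lceil t/\eta\rceil$ put $V_k=G$.

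*The dual process.* Given the atoms, the class (15) is preserved when we go backward in time.

- Between atoms, apply $\varepsilon^sP_s$ to $\psi$ and to each variable of $\Psi$.
- At an atom $(s,y,z)$, add to $\psi$ a point mass $z\psi(y)$ at $y$. To $\Psi$, add one term for each nonempty set $J\subset\{1,\dots,n\}$. This term is $z^{|J|}\Psi$ times a point mass at $y$ in each variable of $J$, with the colors of these variables all set equal to that of the first one.
- At a marking, average $\Psi$ over the new colors.
- At time $t_i$, add $\varphi_i$ to $\psi$.

The second rule is obtained by expanding $(Z+zZ(y)\mathbf e_{y,\mathsf c})^{\otimes n}$ and averaging over $\mathsf c$. Each rule preserves $|\Psi|\le\psi^{\otimes n}$.

Thus $V_k=\mathbb EG_k$ for a random function $G_k$ of the form (15). By (20), its exponent $\psi_k(y)$ has $L^p$ norm at most $C\delta L^\alpha$ for every $y$. By (16), $V_k$ is bounded and $C\delta L^\alpha$-Lipschitz in total variation.

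*Regularization.* Let $\vartheta=L^{-\alpha'}$ and $K=\vartheta^{-d-2}$, where $\alpha'<\gamma$ is so small that the error in Proposition 15 is $o(1/L)$. We will take $\alpha$ much smaller than $\alpha'$.

Suppose that $[k\eta,k\eta+\vartheta]$ contains no special time. Let $(\Psi^\circ,\psi^\circ)$ be the dual at the end of this interval, and let $\bar G_k$ be given by
$$
\bar\psi=\varepsilon^\vartheta P_\vartheta\psi^\circ,\qquad\bar\Psi=(\varepsilon^\vartheta P_\vartheta)^{\otimes n}\Psi^\circ.
$$
Then $\psi_k\ge\bar\psi$ and $|\Psi_k-\bar\Psi|\le\psi_k^{\otimes n}-\bar\psi^{\otimes n}$. Differentiating (15), we get
$$
|\partial_a(G_k-\bar G_k)(Z)|\le C(\psi_k-\bar\psi)(a)+C\bar\psi(a)\,\langle Z,\psi_k-\bar\psi\rangle\,e^{-\langle Z,\bar\psi\rangle/2}.
$$
Given $\psi^\circ$, the mean of $\psi_k-\bar\psi$ is $((A/\varepsilon)^\vartheta-1)\bar\psi$. So the right side has conditional mean at most $C\vartheta\delta\bar\psi(a)$.

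Since $p_\vartheta\le C\vartheta^{-d/2}$ and $|\nabla p_\vartheta|\le Cp_\vartheta/\vartheta$, the function $\bar G_k$ is $K$-regular when $\int\psi^\circ\le1/\vartheta$. The opposite event has probability at most $C\vartheta\delta L^\alpha$. By Hölder's inequality, $V_k$ is therefore a mixture of $K$-regular functions plus a bounded remainder whose Lipschitz constant is at most $\delta^CL^{2\alpha}\vartheta^{1-1/p}$.

*Summation over blocks.* Stop at the first $k$ for which $z_k<\delta^{-2}$ or $|Z_k|>L^\alpha$. Before then, in a block without marking, (7), (14) and (17) show that both systems end within mean distance $C\delta^3L^{\alpha-1}$ of $P_\eta Z_k$. Here we ignore $\mathcal G^c$, whose probability is $o(1/L)$. We bound the conditional mean of $V_{k+1}(Z_{k+1})-V_k(Z_k)$ in three cases.

1. *The block starts balanced and is more than $2\vartheta$ away from $0$ and the special times.* Apply Proposition 15 to the regular part of $V_{k+1}$, and the distance bound to the remainder. For small $\alpha$, the result is $o(1/L)$.
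2. *The block is not of the first kind and contains no special time.* The bound is $\delta^CL^{2\alpha-1}$. By Proposition 10, the expected number of such blocks is at most $CL(\vartheta+L^{-\gamma/2})$, so their total is $o(1)$.
3. *The block contains a special time.* There are finitely many of these, and with probability tending to one they start balanced. By (7) and (14), both systems then end within $L^{-c}|Z_k|$ of the measure obtained by applying the marking, if any, to $Z_k$, with probability tending to one. The same holds for the continuum model at the special time itself. So the error, including the factor belonging to that time, is $o(1)$.

The factors belonging to earlier times lie in $[0,1]$. Telescoping proves the proposition, provided that stopping is unlikely.

Lemma 9 handles $z_k$. For the mass, apply the stopped estimate to $G(Z)=\exp(-L^{-\alpha/2}|Z|)$ with no other factors. Then $V_0(Z_0)\to1$. By (20) with $r=1$ and the Paley–Zygmund inequality, the continuum model keeps half of its mass with probability bounded below. So $V_k(Z)\le1-c$ whenever $|Z|>L^\alpha$. Since $V_k\le1$, the probability of stopping tends to zero. ∎

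### 6.3. Proof of Theorem 2

Let $\mathsf A$ denote averaging over a partition of $\mathbb T$ into equal cubes whose side $b$ is of order $L^{-\alpha/(d+1)}$. Proposition 16 shows that $|Z[t]|$ is tight. Apply (8) and (14) to the last $b$ units of time. Over this period, both the migration and the heat flow smooth on the scale $\sqrt b\gg b$. Hence, in probability,
$$
\|Z[t]-\mathsf AZ[t]\|\to0,\qquad\|\tilde Z_t-\mathsf A\tilde Z_t\|\to0. \tag{21}
$$

Now use only one color. By Propositions 1 and 16, the measures $Z[t_i]$ converge jointly in law, for the weak topology, to the $Z(t_i,\cdot)$. Let $x$ be an independent uniform point of $\mathbb T$. The value $\mathsf AZ(x)$ is the integral against $Z$ of a function that is $o(L^\alpha)$. So Proposition 16 and (21) also show that, for fixed $s>0$,
$$
\big(Z[t](x),\,P_sZ[t](x),\,|Z[t]|\big)\Rightarrow\big(Z(t,x),\,P_sZ(t,x),\,|Z(t)|\big).
$$
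The densities $Z[t]$ and $P_sZ[t]$ have equal masses, so
$$
\mathbb E\,\frac{\|P_sZ[t]-Z[t]\|}{1+|Z[t]|}=2\,\mathbb E\,\frac{\big(P_sZ[t](x)-Z[t](x)\big)_+}{1+|Z[t]|}.
$$
The variable on the right is bounded by $\|p_s\|_\infty$. The expectation therefore converges to its analogue for $Z(t,\cdot)$, which tends to zero with $s$. As $P_s$ maps weak convergence to $L^1$ convergence, the $Z[t_i]$ converge jointly in law in $L^1(\mathbb T)$.

Finally, put $v_N=\Lambda'(\theta)+\beta/(\theta T)$ in the original units. This has the stated expansion. By Proposition 10, $\|\mathcal Z_N(t,\cdot)-Z_k\|=o(1)|Z_k|$ with probability tending to one, for an index $k=t/\eta-O(\log L)$. By (7) and the closeness of $\bar Z_k$ to $\nu$, the same holds for $\|Z[t]-Z_k\|$. ∎

## 7. Convergence to coalescing polymers

### 7.1. The colors of a uniform sample

A uniformly chosen individual lies near the selection threshold and has very little weight. We must show that its color nevertheless follows the local proportions of the weight.

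By (9), there is $j_0\in[T/2,T]$ with $\int H^*_{j_0}\ge c/L^2$. Since $H^*_{j_0}\le mNe^x$, there is a point $x_*\le-L$ at which
$$
F^*_{j_0}(x_*)=Ne^{x_*}\ge c/L^2. \tag{22}
$$

**Proposition 17.** *In the setting of Section 4, suppose that the set where the total density $\nu(y)$ is below $1/\delta$ has volume $o(1)$. Let $a_1,\dots,a_n$ be the rescaled sites of a uniform sample from generation $j_0$. For continuous functions $g_1,\dots,g_n$,*
$$
\mathbb E\prod_lg_l(a_l)-\prod_l\int_{\mathbb T}\sum_{\mathsf c}g_l(y,\mathsf c)\frac{\nu(y,\mathsf c)}{\nu(y)}\,dy\longrightarrow0.
$$

*Proof.* Choose $n$ independent uniform *slots*, a slot being a deme together with a rank in $\{1,\dots,N\}$. We first show that they are occupied with high probability, so that this is equivalent to uniform sampling.

Consider a box $\mathsf B$ with $M^d\omega\ge1/\delta$, and put $x=x_*+\log\omega$. This point is in the left layer. Below $-L-\delta$ we have $\Delta_j\le e^{-\delta}$. So we may iterate (10) with the walk killed there, making a negligible error. The density bound in (W3) gives
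$$
\sum_{y\text{ interior to }\mathsf B}\Delta_{j_0}(x,y)\le C\delta L^{-2}\iota_{\mathsf B}+O(e^{-c\delta}).
$$
By (22), $\Delta_{j_0}(x,y)$ equals $Ne^x$ times the expected fraction of slots in deme $y$ that are not occupied by an individual at or above $x$. Moreover $Ne^x\ge c/(\delta L^2M^d)$. Sum over these boxes and use (11). With probability $1-o(1)$, a uniform slot holds an individual $u$ with
$$
\frac1{NM^d}\le C\delta L^2e^{X_u},\qquad X_u\le-L+\delta. \tag{23}
$$
The second inequality holds because the expected number of individuals violating it is at most $Ne^{-\delta}$.

On (23), the probability that the sampled line has a given property is at most $C\delta L^2$ times the expected weight of the lines with that property that end at or below $-L+\delta$. By (W3), the walk stays in $I^+$ and ends in the left layer with probability at most $C\delta^2/L^2$, from any starting point. We deduce that the following hold with probability $1-o(1)$.

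- The line stays in $I^+$ and remains in one box. This follows from (6), the event $\mathcal O$, and the fact that the sampled deme is likely to be interior.
- The bin of its ancestor in generation $0$ lies below $-\delta$, since the other bins carry weight $O(L^{-\gamma/4})$.
- The line avoids the right layer. A visit in the last $\lfloor L^{3/2}\rfloor$ steps is negligible. For an earlier visit, Lemma 5(a) and (W3) bound the expected weight by $C(\delta/L)(\delta^2/L^{3/2})$.

Call a sampled individual *typical* if it satisfies (23) and these three properties. By Lemma 7, two typical individuals have the same ancestor in generation $0$ with probability at most $C\delta^2L^4Te^{-\delta}$.

We may assume that the $g_l$ are constant on types. Write each $g_l$ as the sum of its mean over colors, which depends only on the box, and a centered part. The product of the means gives the claimed limit. So it suffices to show that the expectation tends to zero when $g_1$ is centered.

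Let $V_i$ be the expectation of $\prod_{l\ge2}g_l(a_l)$ on the event that all the sampled individuals are typical, that the first descends from $i$, and that no other does. Then $|V_i|\le C\delta^3e^{X_i}$. Let $i,i'$ be in the same deme and the same bin below $-\delta$. The interchange of Lemma 12 maps the event for $i$ to the event for $i'$, and preserves the product, with two exceptions.

The first exception is $\mathcal X^c$, which contributes at most $C\delta^3e^{-\delta/4}e^{X_i}$. The second is that both $i$ and $i'$ have typical sampled descendants. By independence in the free process, this has probability at most $C\delta^6e^{X_i+X_{i'}}$. Thus (12) applies with $B=C\delta^3$. As $g_1$ is centered, $\sum_ig_1(i)V_i=O(\delta^3L^{-\gamma/4})$. ∎

### 7.2. Proof of Theorem 3

Fix $s_1,\dots,s_q\in(0,t)$ and an integer $r$. At each of the marking times $t-s_i$, append two entries to the color of every individual: an independent uniform label in $\{1,\dots,r\}$, and the dyadic cube of side $2^{-r}$ that contains it. The colors of the sample determine the $\xi_N(s_i)$ to within $C2^{-r}$. They determine the $\Pi_N(s_i)$ except with probability $qn^2/r$.

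By Proposition 10 and (8), generation $\lceil tT_N\rceil-j_0$ is balanced with probability tending to one, and its measure $\nu$ is within $o(1)$ of $Z[t]/|Z[t]|$. By Section 6.3 and the positivity in Proposition 1, the volume condition of Proposition 17 holds in probability. Let $x_1,\dots,x_n$ be independent uniform points of $\mathbb T$, and let $\Theta=\prod_ie^{-\langle Z[t_i],\varphi_i\rangle}$, with fixed continuous $\varphi_i\ge0$ and $t_i\le t$. Up to $o(1)$, the variable $\Theta$ is determined by the process up to that generation. Proposition 17 and (21) give
$$
\mathbb E\Big[\Theta\prod_lg_l(a_l)\Big]=\mathbb E\Big[\Theta\prod_l\frac{\sum_{\mathsf c}g_l(x_l,\mathsf c)\,\mathsf AZ[t](x_l,\mathsf c)}{\mathsf AZ[t](x_l)}\Big]+o(1). \tag{24}
$$

The denominators are tight in $(0,\infty)$, both for the population and for the continuum model. We may therefore replace each reciprocal $1/X$ by $\int_{1/B}^Be^{-uX}du$, with an error that vanishes as $N\to\infty$ and then $B\to\infty$. Given the $x_l$ and the integration variables, the resulting product is a bounded multiple of a function of the form (15). By Proposition 16 and (21), the right side of (24) thus differs by $o(1)$ from the same expression with $\tilde Z$ in place of $Z[\cdot]$ and without $\mathsf A$.

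In the continuum model, a color drawn according to the local proportions at $(t,x)$ is obtained by following a polymer back to its most recent atom, or to time $0$ if it has none. One takes the color found there and applies the later markings. Each atom chose its own color by the same rule. Given the atoms, the $n$ colors therefore have the law obtained by running the coalescing polymers of Section 1.3 and giving independent labels to distinct lines at each marking time.

Now apply Proposition 1 and let $r\to\infty$. The locations $\xi_N(0)$ are included through the $g_l$, and the factor $\Theta$ gives the joint convergence with the front. ∎
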